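\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\title[A short proof of Bjerkl\"ov's theorem]
{A short proof of Bjerkl\"ov's theorem on quasi-periodic Schr\"odinger cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a $C^2$ function on the circle whose only critical points are a non-degenerate maximum and a non-degenerate minimum. Consider the operators
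$$
(H_\theta u)_n=-(u_{n+1}+u_{n-1})+\la f(\theta+n\om)u_n,
$$
with $\om$ Diophantine and $\la$ large. We give a short proof of the following theorem of Bjerkl\"ov:

(1) the Lyapunov exponent is at least $\frac23\log\la$ at every energy;

(2) every endpoint of a spectral gap is an eigenvalue of some $H_\theta$, with an exponentially decaying eigenfunction.

The proof is an induction which does not distinguish between resonant and non-resonant scales. We add an imaginary potential on the singular sites, and propagate one property of one determinant: it has at most two zeros, even after a $C^2$-small perturbation. With $r$ in place of two, the same argument gives (1) for every $C^\infty$ potential without flat points.
\end{abstract}
\maketitle

\section{Introduction}

Let $\T=\R/\Z$. A continuous function $f:\T\to\R$, an irrational $\om\in\T$ and a coupling constant $\la>0$ determine, for each energy $E\in\R$, the Schr\"odinger cocycle
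$$
(\theta,x)\mapsto(\theta+\om,A_E(\theta)x),\qquad
A_E(\theta)=\begin{pmatrix}0&1\\-1&\la f(\theta)-E\end{pmatrix},
$$
on $\T\times\R^2$. We write its iterates as $(\theta,x)\mapsto(\theta+n\om,A_E^n(\theta)x)$, $n\in\Z$. They generate the solutions of $H_\theta u=Eu$, where
$$
(H_\theta u)_n=-(u_{n+1}+u_{n-1})+\la f(\theta+n\om)u_n,
$$
through the relation $(u_{n-1},u_n)^T=A^n_E(\theta)(u_{-1},u_0)^T$. As operators on $l^2(\Z)$, all the $H_\theta$ have the same spectrum $\sigma(H)$. By a \emph{gap} we mean a component of $\R\setminus\sigma(H)$.

We shall use two further classical facts. The first is Kingman's theorem: there is a number $\gamma(E)$, the \emph{Lyapunov exponent}, such that
\begin{equation}\label{kingman}
\lim_{n\to\infty}\frac1n\log\|A_E^n(\theta)\|=\gamma(E)\quad\text{for a.e. }\theta .
\end{equation}
The second is that
\begin{equation}\label{bounded}
E\in\sigma(H)\ \Longrightarrow\ H_\theta u=Eu\ \text{ for some $\theta\in\T$ and some bounded $u\neq0$.}
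\end{equation}
Indeed, for $E\in\sigma(H)$ the cocycle is not uniformly hyperbolic \cite{Jo}, and such a cocycle has a non-zero bounded orbit \cite{SaSe}. Proofs in the discrete setting can be found in \cite{Zh}.

The frequency is assumed to be Diophantine: for some $\kappa>0$ and $\tau\ge1$,
\begin{equation}\label{DC}
\operatorname{dist}(q\om,\Z)>\kappa|q|^{-\tau}\quad\text{for every integer }q\neq0 .
\end{equation}
Our purpose is to give a short proof of the following result, which is \cite[Theorem 1]{Bj2}. (There the phase is shifted by $\om$, which does not affect the statement.)

\begin{thm}[Bjerkl\"ov]\label{main}
Let $f\in C^2(\T,\R)$ have precisely two critical points, with $f''\neq0$ at both, and let $\om$ satisfy \eqref{DC}. There is $\la_0=\la_0(f,\kappa,\tau)$ such that the following holds whenever $\la>\la_0$.
\begin{enumerate}
\item $\gamma(E)\ge\frac23\log\la$ for every $E\in\R$.
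\item If $E$ is an endpoint of a gap, then for some $\theta\in\T$ the equation $H_\theta u=Eu$ has a non-zero solution which decays exponentially at $+\infty$ and at $-\infty$.
\end{enumerate}
\end{thm}

\begin{rem}
a) We shall see that at an endpoint of a gap \emph{every} bounded solution decays exponentially.

b) The paper \cite{Bj2} also contains a second theorem, on minimality of the projective action of the cocycle. We do not treat it here.
\end{rem}

The proof of (1) uses only the following property of $f$, with $r=2$. Let $r\geq 2$ be an integer and $f\in C^r(\T,\R)$.
\begin{itemize}
\item[$(Z_r)$] There is $b>0$ such that no real function $g$ with $\|g-f\|_{C^r(\T)}<b$ takes the same value at $r+1$ distinct points.
\end{itemize}
The value of $r$ makes no difference to the argument, so we prove the following.

\begin{thm}\label{general}
Let $f$ satisfy $(Z_r)$ and let $\om$ satisfy \eqref{DC}. There is $\la_0=\la_0(f,r,\kappa,\tau)$ such that
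$$
\gamma(E)\ge\log\la-(\log\la)^{1/3}\quad\text{for all $\la>\la_0$ and $E\in\R$.}
$$
\end{thm}

\begin{rem}\label{remZ}
a) The function $f$ of Theorem \ref{main} satisfies $(Z_2)$. Any $g$ which is $C^2$-close to $f$ has exactly two critical points, whereas a function on the circle which takes some value three times has at least three, by Rolle's theorem.

b) Suppose that $f$ is $C^\infty$ and has no flat point, that is, at each point some derivative of positive order is non-zero. Cover $\T$ by finitely many closed arcs $I_k$ such that some $f^{(j_k)}$, $j_k\ge1$, has no zero on $I_k$. Rolle's theorem then gives $(Z_r)$ with $r=\sum j_k$. In particular, Theorem \ref{general} applies to all smooth Morse functions. We do not know of an earlier proof in this generality.
\end{rem}

\medskip
Let us place these statements in the literature. For large $\la$, lower bounds of order $\log\la$ at all energies were obtained by Herman \cite{H} for trigonometric polynomials, by Sorets and Spencer \cite{SS} for analytic $f$, and by Klein \cite{Kl} for non-flat Gevrey $f$ and strongly Diophantine $\om$. Eliasson \cite{El} had proved pure point spectrum for non-flat Gevrey potentials. For general potentials of finite smoothness there are results in which frequencies or energies are excluded, or the potential is varied \cite{Bj1,Bj3,Ch}.

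The study of the potentials in Theorem \ref{main} goes back to the localization theorems of Sinai \cite{Sin} and of Fr\"ohlich, Spencer and Wittwer \cite{FSW}. Wang and Zhang \cite{WZ}, building on Young \cite{Y}, proved (1) with any constant less than $1$ in place of $2/3$. They also suggested that $C^r$ estimates might give access to more general potentials, at the price of new types of resonance. More recent multiscale treatments are due to Forman and VandenBoom \cite{FV} and to Cao, Shi and Zhang \cite{CSZ1}. The proofs in \cite{Bj2,WZ,FV,CSZ1} follow certain curves, formed by directions or by eigenvalues, from one scale to the next. They classify the possible shapes of these curves, and establish lower bounds on first or second derivatives separately in the resonant and non-resonant cases. The proof below needs no such classification, and it estimates derivatives only from above. The energy is never varied.

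The closest precedents for our method concern analytic potentials. Bourgain \cite{Bo} followed the two complex zeros of a determinant through a multiscale analysis of the almost Mathieu operator. Cao, Shi and Zhang \cite{CSZ2} extended this to any number of zeros, and avoided case distinctions by a pigeonhole choice of scales. Our Lemma \ref{towers} is a choice of the same kind. Those papers count zeros by complex analysis, which is not available here, and we use a real-variable substitute. The lemma on products that it requires plays a role similar to that of the transversality estimate for products in \cite{El}. Imaginary potentials are a standard device in the study of scattering resonances (see, e.g., \cite{St}), and our determinant is of Birman--Schwinger type. Finally, the idea that gap edges correspond to tangencies is taken from \cite{Bj2}.

\medskip
Section \ref{basic} fixes the notation and contains two covering lemmas. The induction is carried out in Section \ref{induction}, and the theorems are deduced from it in Section \ref{proofs}. The lemma on products is a piece of one-variable calculus, and is proved in Appendix \ref{app}.

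\section{Notation and elementary estimates}\label{basic}

Fix $r\ge2$, a function $f$ satisfying $(Z_r)$, and $\om$ satisfying \eqref{DC}. Unless otherwise stated, the positive constants $C,c$, the constants in $O(\cdot)$, and the meaning of ``large'' depend only on $f,r,\kappa,\tau$.

Let $\la\geq 2$. If $|E|>\la(\max|f|+1)$, then $E\notin\sigma(H)$ and $|\la f-E|\ge\la$. The solution with $(u_{-1},u_0)=(0,1)$ then satisfies $|u_{n+1}|\ge(\la-1)|u_n|$ for $n\ge0$, so that $\gamma(E)\ge\log(\la-1)$. We may therefore assume that $|E|\le\la(\max|f|+1)$. Put
$$
v=f-E/\la,\qquad T_\theta=\la^{-1}(H_\theta-E).
$$
The self-adjoint matrix $T_\theta$ has the entries $v(\theta+n\om)$ on the diagonal and $-1/\la$ next to it. The $C^r$ norm of $v$ is at most $C$.

\subsection{Functions and matrices}
Functions are complex-valued unless otherwise stated. We use the submultiplicative norm
$$
\|g\|_{C^r(U)}=\sum_{j=0}^r\frac1{j!}\sup_U|g^{(j)}|,
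$$
defined for functions which are $C^r$ near the set $U$. The open arc with centre $x$ and radius $\rho$ is $B(x,\rho)$. We fix a smooth function $\zeta:\R\to[0,1]$ which is supported in $(-1,1)$ and equals $1$ on $[-1/2,1/2]$. For small $\rho$ we regard $\zeta((\theta-x)/\rho)$ as a function on $\T$, supported in $B(x,\rho)$.

Let $X,Y$ be $n\times n$ matrices of functions. Suppose that their entries have $C^r(U)$ norm at most $M$, where $M\ge1$, and that the entries of $X-Y$ have norm at most $\ve$. Expanding the determinants gives
\begin{equation}\label{det1}
\|\det X\|_{C^r(U)}\le(nM)^n,\qquad\|\det X-\det Y\|_{C^r(U)}\le n(nM)^n\ve .
\end{equation}
Norms without a subscript are $l^2$ norms or the corresponding operator norms. Since $|\det X|$ is the product of the singular values of $X$, we also have
\begin{equation}\label{det2}
|\det X|\,\|y\|\le\|X\|^{n-1}\|Xy\|\quad\text{for all }y\in\mathbb{C}^n .
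\end{equation}

For a matrix $X$ indexed by $\Z$, and $\Lambda\subset\Z$, let $X[\Lambda]$ be the submatrix with rows and columns in $\Lambda$. Let $P_\Lambda$ be the coordinate projection onto $\Lambda$. For $\mu\geq0$ put
$$
\|X\|_{(\mu)}=\sum_{j\in\Z}e^{\mu|j|}\sup_n|X(n,n+j)|.
$$
The matrices for which this is finite form a Banach algebra, and $\|X\|_{(\mu)}$ dominates the operator norms on $l^2(\Z)$ and $l^\infty(\Z)$.

\subsection{Counting zeros}
Let $U$ be $\T$ or a finite union of open arcs. For $g\in C^r(U)$ define
$$
\beta_U(g)=\inf\big\{\|p\|_{C^r(U)}:\ p=g\text{ at $r+1$ distinct points of }U\big\}.
$$
This is the distance from $g$ to the functions with more than $r$ zeros. Taking real parts, we see from $(Z_r)$ that $\beta_\T(v)\ge b$. For any $g_1,g_2,a\in C^r(U)$ we have
\begin{equation}\label{stable}
\beta_U(g_1)\le\|a\|_{C^r(U)}\,\beta_U(g_2)+\|g_1-ag_2\|_{C^r(U)},
\end{equation}
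because $ap+(g_1-ag_2)$ equals $g_1$ wherever $p=g_2$.

\begin{lem}\label{sublevel}
If $K$ is large and $\beta_U(g)\ge e^{-K}$, then the set $\{\theta\in U:|g(\theta)|\le e^{-2rK}\}$ can be covered by $r$ arcs of radius $e^{-K}$.
\end{lem}

\begin{proof}
Otherwise the set contains points $x_0,\dots,x_r$ at mutual distances at least $e^{-K}$. The function $\sum_jg(x_j)\zeta(e^K(\theta-x_j))$ equals $g$ at these points, and its $C^r$ norm is at most $Ce^{-rK}<e^{-K}$.
\end{proof}

The next lemma is the only place in the induction where \eqref{DC} is used.

\begin{lem}\label{towers}
Let $K$ be a large integer, and let $S\subset\T$ be covered by $r$ arcs of radius $e^{-K}$. Then there are an integer $L\in[K^6,K^{7^r}]$, a number $\rho\in[e^{-K},5^re^{-K}]$ and a set $\mathcal C\subset\T$ of at most $r$ points such that
\begin{itemize}
\item[(a)] the arcs $B(x+m\om,\rho)$, with $x\in\mathcal C$ and $0\le m\le L/2$, cover $S$;
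\item[(b)] the arcs $B(x+m\om,2\rho)$, with $x\in\mathcal C$ and $0\le m\le2L^6$, are pairwise disjoint.
\end{itemize}
\end{lem}

\begin{proof}
Start with $L=K^6$, $\rho=e^{-K}$ and the centres of the given arcs, so that (a) holds. If (b) fails, then $x'\in B(x+m\om,4\rho)$ for some $x,x'\in\mathcal C$ and $0\le m\le2L^6$ with $(x,m)\neq(x',0)$. Since $4\rho<\kappa(2L^6)^{-\tau}$, condition \eqref{DC} shows that $x\neq x'$. Delete $x'$ from $\mathcal C$, and replace $\rho$ by $5\rho$ and $L$ by $L^7$. This preserves (a), because $2L^6+L/2\le L^7/2$. We can do this at most $r-1$ times, so $L$ and $\rho$ stay in the stated ranges, and in the end (b) holds.
\end{proof}

\section{The induction}\label{induction}

\subsection{The method and the inductive assumption}
When $E\in\sigma(H)$ the operator $T_\theta$ has no inverse. We make it invertible by adding an imaginary potential on a sparse set of sites. Each step of the induction makes this set much sparser.

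A \emph{damping} is a pair $(\chi,h)$, where $\chi:\T\to[0,1]$ is $C^r$ and $h\ge1$ is an integer. Let $S$ be the (closed) support of $\chi$, and define the diagonal matrix
$$
W_\theta=\sum_{m\in\Z}\chi(\theta+m\om)P_{[m,m+h)} .
$$
The integer intervals $[m,m+h)$ with $\theta+m\om\in S$ are called the \emph{blocks} of $\theta$. Replacing $\theta$ by $\theta+m\om$ only shifts the indices of $T_\theta$ and $W_\theta$ by $m$. We often omit $\theta$ from the notation.

\begin{defn}\label{good}
A damping is \emph{$(K,\mu)$-good} if $h\le K$ and the following hold.
\begin{itemize}
\item[(A1)] $\|\chi\|_{C^r(\T)}\le e^{K^3}$, and $S$ is covered by $r$ arcs of radius $e^{-K}$.
\item[(A2)] For every $\theta$, any two blocks of $\theta$ are at distance at least $K^6/\mu$.
\item[(A3)] For every $\theta$, the inverse $G_\theta=(T_\theta+iW_\theta)^{-1}$ exists, and $\|G_\theta\|_{(\mu)}\le e^{K^3}$.
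\item[(B)] The function $\vp(\theta)=\det\big(1-i\chi(\theta)G_\theta[\{0,\dots,h-1\}]\big)$ satisfies $\beta_\T(\vp)\ge e^{-K^3}$.
\end{itemize}
\end{defn}

By (A2) the blocks are disjoint, so $0\le W\le1$. Note also that $\vp=1$ outside $S$. The map $\theta\mapsto T_\theta+iW_\theta$ is $C^r$ with values in our Banach algebra, and its derivatives of orders $1,\dots,r$ have norm at most $e^{O(K^3)}$. Repeated use of $G'=-G(T+iW)'G$, followed by \eqref{det1}, gives
\begin{equation}\label{entries}
\|G(m,n)\|_{C^r(\T)}\le e^{O(K^3)-\mu|m-n|},\qquad\|\vp\|_{C^r(\T)}\le e^{O(K^4)} .
\end{equation}
These bounds use only (A1)--(A3).

Here is the idea of the step. The function $\vp$ vanishes exactly when invertibility is lost on removing the damping from the block at the origin. We gather nearby blocks into boxes which lie far apart. The corresponding determinant $D$ for a whole box is very close to a product of translates of $\vp$. Such a product only rearranges the zeros of $\vp$, so $D$ again has at most $r$ zeros. It is therefore small only on $r$ tiny arcs, and away from these arcs the damping can be removed. A resonance just means that a box contains several blocks.

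\subsection{The base case}

\begin{lem}\label{base}
Let $\la$ be large, let $K_0$ be the integer part of $(\frac12\log\la)^{1/6}$, and let $\mu_0=\log\la-K_0^2$. Then $K_0^6\le\mu_0\le3K_0^6$, and there is a $(K_0,\mu_0)$-good damping.
\end{lem}

\begin{proof}
Write $K=K_0$. The bounds on $\mu_0$ follow from $2K^6\le\log\la\le3K^6$. Take
$$
h=1,\qquad\chi=\zeta(v^2/\delta^2),\qquad\delta=e^{-2rK}.
$$
Then $\|\chi\|_{C^r(\T)}\le e^{O(K)}$, and Lemma \ref{sublevel} applied to $v$ gives (A1). The blocks are single sites and $K^6/\mu_0\le1$, so (A2) holds.

The diagonal entries of $T+iW$ have modulus at least $\delta/2$. Its off-diagonal part has $\|\cdot\|_{(\mu_0)}$-norm $2e^{\mu_0}/\la=2e^{-K^2}$. A Neumann series gives $\|G\|_{(\mu_0)}\le4/\delta$, and hence (A3).

The $(0,0)$ entry of the identity $(T+iW)G=1$ shows that
$$
(v+i\chi)\vp=v-i\la^{-1}\chi\cdot\big(G(1,0)+G(-1,0)\big).
$$
By \eqref{entries}, the last term has $C^r$ norm at most $e^{-K^6}$. So \eqref{stable} yields
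$$
b\le\beta_\T(v)\le e^{O(K)}\beta_\T(\vp)+e^{-K^6},
$$
which implies (B).
\end{proof}

\subsection{The inductive step}

\begin{prop}\label{step}
Let $K$ be a large integer and $2\le\mu\le3K^6$. If there is a $(K,\mu)$-good damping, then there is an $(L,\mu-1/L)$-good damping for some integer $L\in[K^6,K^{7^r}]$.
\end{prop}

\begin{proof}
Let $(\chi,h)$ be $(K,\mu)$-good. Apply Lemma \ref{towers} to $S$, and put
$$
J=\bigcup_{x\in\mathcal C}B(x,\rho),\qquad\Lambda=[0,L)\cap\Z,\qquad P=P_\Lambda,\qquad\wt\mu=\mu-1/L .
$$
Call the intervals $\Lambda+n$ with $\theta+n\om\in J$ the \emph{boxes} of $\theta$. By (b), any two boxes are at distance greater than $L^6$. By (a), every block has the form $[n+m,n+m+h)$, where $\Lambda+n$ is a box and $0\le m\le L/2$. In particular, every block lies in a box. For $\theta\in J$ the interval $\Lambda$ is itself a box, and we define
$$
F(\theta)=(1-iW_\theta G_\theta)[\Lambda],\qquad D(\theta)=\det F(\theta).
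$$

\medskip
\noindent\emph{Step 1 (the zeros of $D$).} We claim that
\begin{equation}\label{D}
D=1\text{ near }\partial J,\qquad\|D\|_{C^r(J)}\le e^{O(K^4)},\qquad\beta_J(D)\ge e^{-K^5}.
\end{equation}
By (a) and (b), the closed set $S$ misses $\partial J+m\om$ for $0\le m\le L/2$. So $\Lambda$ contains no block when $\theta$ is near $\partial J$, which gives the first claim.

Let $I$ be one of the arcs of $J$, and let $N_I$ be the set of integers $m\in[0,L/2]$ for which $I+m\om$ meets $S$. By (b), an arc of radius $e^{-K}$ meets at most one of these translates. Hence $N_I$ has at most $r$ elements. Define $\Pi$ on $J$ by
$$
\Pi(\theta)=\prod_{m\in N_I}\vp(\theta+m\om)\quad\text{for }\theta\in I .
$$
Fix $\theta_0\in I$, and let $\Omega$ be the union of those blocks of $\theta_0$ which lie in $\Lambda$. It has at most $rK$ sites. Since $S$ is closed, $W_\theta$ vanishes on $\Lambda\setminus\Omega$ for $\theta$ near $\theta_0$, and then $D=\det\big((1-iWG)[\Omega]\big)$. If we replace by zero the entries which join different blocks, this determinant becomes $\Pi$. By (A2) and \eqref{entries}, those entries have $C^r$ norm at most $e^{O(K^3)-K^6}$. Applying \eqref{det1} near each $\theta_0$, we obtain the second claim, and also
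\begin{equation}\label{DPi}
\|D-\Pi\|_{C^r(J)}\le e^{O(K^4)-K^6}.
\end{equation}

Suppose that the third claim fails. By \eqref{DPi}, there are $r+1$ points of $J$ at which $\Pi$ equals a function of $C^r(J)$ norm at most $\ve=2e^{-K^5}$. Apply Lemma \ref{product}, with $M=e^{O(K^4)}$, on each arc $I=B(x,\rho)$ containing some of these points. It assigns to each such point $\theta\in I$ an index $m\in N_I$ for which
$$
\vp(\theta+m\om)=p_{I,m}(\theta-x),
$$
where the $p_{I,m}$ are polynomials of degree at most $r$ with coefficients bounded by $e^{-cK^5}$. By (b), the resulting $r+1$ points $\theta+m\om$ are distinct, and at each of them $\vp$ equals the function
$$
\xi\mapsto\sum_{I}\sum_{m\in N_I}p_{I,m}(\xi-x-m\om)\,\zeta\Big(\frac{\xi-x-m\om}{2\rho}\Big).
$$
The $C^r(\T)$ norm of this function is at most $C\rho^{-r}e^{-cK^5}<e^{-K^3}$. This contradicts (B), and \eqref{D} is proved.

\medskip
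\noindent\emph{Step 2 (the new damping; conditions (A1) and (A2)).} Let $\delta=e^{-2rL}$, and put
$$
\wt\chi=\zeta(|D|^2/\delta^2)\ \text{ on }J,\qquad\wt\chi=0\ \text{ on }\T\setminus J .
$$
The new damping is $(\wt\chi,L)$, and we mark the objects attached to it with a tilde. By \eqref{D}, the function $\wt\chi$ is $C^r$, its support lies in $J$, and $\|\wt\chi\|_{C^r(\T)}\le e^{O(L)}$. Since $\beta_J(D)\ge e^{-L}$, Lemma \ref{sublevel} gives (A1). Every new block is a box and $\wt\mu\geq1$, so (A2) holds.

Put $V=W-\wt W$. This matrix is diagonal, vanishes outside the boxes, and has norm at most $1$. For $\theta\in J$ let
$$
F_1=(1-iVG)[\Lambda]=F+i\wt\chi\,G[\Lambda].
$$

\medskip
\noindent\emph{Step 3 (changing the damping in one box).} We show that
\begin{equation}\label{F1}
\|F_1(\theta)^{-1}\|\le e^{O(L^2)}\quad\text{for all }\theta\in J .
\end{equation}
Let $y$ be a vector supported in $\Lambda$, and put $u=Gy$ and $z=F_1y=y-iPVu$. Then
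$$
z=\big(T+i(1-P)W+i\wt\chi P\big)u .
$$
Take the imaginary part of the inner product with $u$. Since $T$ is self-adjoint, $W\ge0$ and $z=Pz$, we get $\wt\chi\|Pu\|^2\le\|z\|\,\|Pu\|$. Thus $\wt\chi\|Pu\|\le\|z\|$.

If $|D|\le\delta/2$, then $\wt\chi=1$, and $\|y\|=\|z+iVPu\|\le2\|z\|$. If $|D|>\delta/2$, we use instead $\|Fy\|=\|z-i\wt\chi Pu\|\le2\|z\|$. As $\|F\|\le e^L$, inequality \eqref{det2} then gives $\|y\|\le4\delta^{-1}e^{L^2}\|z\|$. This proves \eqref{F1}.

\medskip
\noindent\emph{Step 4 (condition (A3)).} Fix $\theta\in\T$, and let $Q$ be the projection onto the union of its boxes. Write
$$
1-iVGQ=\Gamma+R,
$$
where $R$ consists of the entries which join different boxes. The matrix $\Gamma$ is block diagonal. It equals $F_1(\theta+n\om)$ on each box $\Lambda+n$, and the identity outside the boxes. By \eqref{F1} and $\mu\le3L$, we have $\|\Gamma^{-1}\|_{(\wt\mu)}\le e^{O(L^2)}$. On the other hand,
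$$
\|R\|_{(\wt\mu)}\le e^{-(\mu-\wt\mu)L^6}\|G\|_{(\mu)}\le e^{K^3-L^5}.
$$
A Neumann series now gives $\|(1-iVGQ)^{-1}\|_{(\wt\mu)}\le e^{O(L^2)}$.

We have $T+i\wt W=(1-iVG)(T+iW)$ and $QV=V$. Recall that if $1-YX$ is invertible, then $1-XY$ has the inverse $1+X(1-YX)^{-1}Y$. Taking $X=Q$ and $Y=iVG$, we see that $T+i\wt W$ has the inverse
$$
\wt G=G+iGQ(1-iVGQ)^{-1}VG .
$$
Hence $\|\wt G\|_{(\wt\mu)}\le e^{O(L^2)}\le e^{L^3}$.

\medskip
\noindent\emph{Step 5 (condition (B)).} Let $\theta\in J$. Restricting the resolvent identity $\wt G=G+i\wt GVG$ to $\Lambda$ gives
$$
\wt G[\Lambda]\,F_1=G[\Lambda]+\mathcal E,\qquad\text{where }\ \mathcal E=i\big(\wt G(1-P)VG\big)[\Lambda].
$$
For all $\theta\in J$, the matrix $(1-P)V$ vanishes at the sites within distance $L^6$ of $\Lambda$. By \eqref{entries}, which now applies to both dampings, the entries of $\mathcal E$ have $C^r(J)$ norm at most $e^{O(L^3)-L^6}$. Moreover,
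$$
\big(1-i\wt\chi\,\wt G[\Lambda]\big)F_1=F_1-i\wt\chi\,G[\Lambda]-i\wt\chi\,\mathcal E=F-i\wt\chi\,\mathcal E .
$$
The entries of $F$ and $F_1$ have $C^r(J)$ norm at most $e^{O(L)}$. Taking determinants and using \eqref{det1}, we find
$$
\|\wt\vp\det F_1-D\|_{C^r(J)}\le e^{-L^5},\qquad\|\det F_1\|_{C^r(J)}\le e^{O(L^2)} .
$$
Now \eqref{D} and \eqref{stable} give
$$
e^{-L}\le\beta_J(D)\le e^{O(L^2)}\beta_J(\wt\vp)+e^{-L^5},
$$
so $\beta_J(\wt\vp)\ge e^{-L^3}$. Outside $J$ we have $\wt\vp=1$, and there $\wt\vp$ cannot agree with a function of norm less than $1$. Therefore $\beta_\T(\wt\vp)\ge e^{-L^3}$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{general}}\label{proofs}

Let $\la$ be large. Lemma \ref{base} and Proposition \ref{step} provide a $(K_k,\mu_k)$-good damping for every $k\ge0$, where
\begin{equation}\label{scales}
K_k^6\le K_{k+1}\le K_k^{7^r},\qquad\log\la\ge\mu_0\geq\mu_k\ge\mu_0-1\ge\log\la-(\log\la)^{1/3}.
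\end{equation}
Here we used that $\sum_k1/K_k\le1$. In particular, the hypothesis $2\le\mu_k\le3K_k^6$ holds at every step.

\subsection{The Lyapunov exponent}
Consider the $k$th damping, and write $K=K_k$, $\mu=\mu_k$ and $N=K^4$. By (A1), the matrix $W_\theta$ vanishes on $[-N,N]$ for all $\theta$ outside a set of measure $O(K^4e^{-K})$. For such $\theta$, let $u$ solve $H_\theta u=Eu$ with $(u_{-1},u_0)=(0,1)$, and let $y=P_{[-N,N]}u$. Then $Wy=0$, so $y=GTy$. The vector $Ty$ is supported on the four sites $\pm N,\pm(N+1)$, and its entries are bounded by the largest value of $|u|$ at these sites. By (A3),
$$
1=|y_0|\le e^{K^3-\mu N}\max\big\{\|A_E^{N+1}(\theta)\|,\|A_E^{-N}(\theta)\|\big\}.
$$
Now let $k\to\infty$. Since $\|A_E^{-N}(\theta)\|=\|A_E^N(\theta-N\om)\|$, it follows from \eqref{kingman} that $N^{-1}$ times the logarithm of this maximum tends to $\gamma(E)$ in measure. Hence $\gamma(E)\ge\inf_k\mu_k$. By \eqref{scales}, this proves Theorem \ref{general}. By Remark \ref{remZ}a), it also proves part (1) of Theorem \ref{main}. \qed

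\subsection{The endpoints of the gaps}
We first note that approximate solutions of $Ty=0$ give approximate zeros of $\vp$.

\begin{lem}\label{nearzero}
Consider a $(K,\mu)$-good damping with $\mu\ge2$. Let $\theta\in\T$, $y\in l^\infty(\Z)$ and $z=W_\theta y$. Suppose that $z_j\ne0$ and
\begin{equation}\label{peak}
|z_n|\le e^{3K^3+|n-j|}|z_j|\quad\text{for all }n\in\Z .
\end{equation}
If $[m,m+h)$ is the block of $\theta$ which contains $j$, then
$$
|\vp(\theta+m\om)|\le e^{O(K^4)}\Big(e^{-K^6/2}+\frac{\|T_\theta y\|_{\infty}}{|z_j|}\Big).
$$
\end{lem}

\begin{proof}
Let $\Omega$ be this block, $P=P_\Omega$ and $X=(1-iWG)[\Omega]$, so that $\det X=\vp(\theta+m\om)$. Multiplying the identity $y=G(iz+Ty)$ by $PW$ gives
$$
XPz=iPWG(1-P)z+PWGTy .
$$
By (A2), the support of $(1-P)z$ is at distance at least $K^6/\mu$ from $\Omega$. By (A3), \eqref{peak} and $\mu-1\ge\mu/2$, the first term on the right therefore has norm at most $e^{O(K^3)-K^6/2}|z_j|$. The second has norm at most $e^{O(K^3)}\|Ty\|_\infty$. Since $\|Pz\|\ge|z_j|$ and $\|X\|^{h-1}\le e^{O(K^4)}$, the lemma follows from \eqref{det2}.
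\end{proof}

We now prove part (2) of Theorem \ref{main}. Thus $r=2$, and $E$ is an endpoint of a gap. There is $\eta>0$ such that the common spectrum of the operators $T_\theta$ misses one of the intervals $(0,\eta)$ and $(-\eta,0)$. From here on $\la$ and $E$ are fixed, and constants may depend on them and on $\eta$.

By \eqref{bounded} and a shift of indices, there are $\theta$ and $u$ with
$$
T_\theta u=0,\qquad\|u\|_\infty=1,\qquad|u_0|\ge1/2 .
$$
We claim that $|u_n|\le e^{-|n|/4}$ for all large $|n|$. Suppose that this fails for some $n$ with $|n|$ very large. Choose $k$ with $K_k^4\le|n|<K_{k+1}^4$, consider the $k$th damping, and write $K=K_k$, $\mu=\mu_k$. Then $K$ is very large, and $K^4\le|n|\le K^C$. We shall find three approximate zeros of $\vp$, and so contradict (B).

\medskip
\noindent\emph{Step 1 (two distant zeros).} Let $z=W_\theta u$, so that $u=iG_\theta z$ and $0<\|z\|_\infty\le1$. For $a=0$ and for $a=n$, choose a site $j=j_a$ which maximizes $|z_j|e^{-|j-a|}$. Then \eqref{peak} holds by the triangle inequality, and (A3) gives
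$$
|u_a|\le e^{K^3}|z_{j_a}|e^{-|j_a-a|}.
$$
Consequently,
\begin{equation}\label{sites}
|z_{j_0}|\ge\tfrac12e^{-K^3},\qquad|j_0|\le2K^3,\qquad|j_n-n|\le|n|/4+K^3 .
\end{equation}
Let $[m_a,m_a+h)$ be the block which contains $j_a$. Put $x=\theta+m_0\om$ and $x'=\theta+m_n\om$. By Lemma \ref{nearzero},
\begin{equation}\label{two}
|\vp(x)|,\ |\vp(x')|\le e^{O(K^4)-K^6/2}.
\end{equation}
By \eqref{sites} we have $0<|m_n-m_0|\le2|n|\le2K^C$. So \eqref{DC} shows that the distance between $x$ and $x'$ is at least $2e^{-K}$.

\medskip
\noindent\emph{Step 2 (the zero at $x$ is double).} Let $t=e^{-K^5}$. We show that
\begin{equation}\label{three}
|\vp(x+t)|\le e^{O(K^4)}t^{3/2}.
\end{equation}
Let $N$ be the integer part of $K^6/(2\mu)$, and recall that $2\le\mu\le\log\la$. The interval $[m_0-N,m_0+N]$ contains $0$ and $j_0$, so the restriction of $u$ to it has norm between $1/2$ and $K^3$. Let $w$ be this restriction, extended by zero and normalized in $l^2(\Z)$. By (A2), the sites $m_0\pm N$ and $m_0\pm(N+1)$ are at distance at least $K^6/(3\mu)$ from all blocks. Since $u=iGz$, we have $|u|\le e^{K^3-K^6/3}$ at these sites. Together with \eqref{sites}, this gives
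\begin{equation}\label{w}
\|T_\theta w\|\le t^2,\qquad|\chi(x)w_{j_0}|\ge e^{-2K^3}.
\end{equation}
Because $f$ is $C^2$, we have $\|T_{\theta\pm t}-T_\theta\|=O(t)$ and $\|T_{\theta+t}+T_{\theta-t}-2T_\theta\|=O(t^2)$. Hence
$$
\|T_{\theta\pm t}w\|^2=O(t^2),\qquad\big\langle(T_{\theta+t}+T_{\theta-t})w,w\big\rangle=O(t^2).
$$

We now use the gap, much as in Temple's inequality. Let $s=1$ if the spectrum misses $(0,\eta)$, and $s=-1$ otherwise. Every point $\xi$ of the spectrum satisfies
$$
|\xi|\le2\xi^2/\eta-s\xi .
$$
Apply this inequality to $T_{\theta+t}$ and to $T_{\theta-t}$ by the spectral theorem, and add the results. We obtain
$$
\big\langle|T_{\theta+t}|w,w\big\rangle+\big\langle|T_{\theta-t}|w,w\big\rangle=O(t^2),
$$
and both terms are non-negative. Let $y$ be the image of $w$ under the spectral projection of $T_{\theta+t}$ for the interval $[-t^{3/2},t^{3/2}]$. Then
$$
\|y\|\le1,\qquad\|T_{\theta+t}y\|\le t^{3/2},\qquad\|y-w\|^2\le t^{-3/2}\big\langle|T_{\theta+t}|w,w\big\rangle=O(t^{1/2}).
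$$
Since $|\chi(x+t)-\chi(x)|\le e^{K^3}t$, it follows from \eqref{w} that $|\chi(x+t)y_{j_0}|\ge e^{-3K^3}$. Thus $[m_0,m_0+h)$ is also a block of $\theta+t$, and the vector $W_{\theta+t}y$ satisfies \eqref{peak} with $j=j_0$. Lemma \ref{nearzero} now gives \eqref{three}.

\medskip
\noindent\emph{Step 3 (the contradiction).} The function
$$
p(\xi)=\Big(\vp(x)+\frac{\vp(x+t)-\vp(x)}{t}(\xi-x)\Big)\zeta\big(e^K(\xi-x)\big)+\vp(x')\,\zeta\big(e^K(\xi-x')\big)
$$
equals $\vp$ at the three distinct points $x$, $x+t$ and $x'$. By \eqref{two} and \eqref{three},
$$
\|p\|_{C^2(\T)}\le e^{O(K^4)}t^{1/2}<e^{-K^3}.
$$
This contradicts (B). Hence $u$ decays exponentially at both ends, and Theorem \ref{main} is proved. \qed

\appendix
\section{Approximate zeros of a product}\label{app}

Every zero of a product is a zero of one of its factors. The lemma below is a version of this fact which survives small perturbations. It was used in Step 1 of the proof of Proposition \ref{step}, with $q\le r+1$, after identifying $B(x,\rho)$ with $(-\rho,\rho)$.

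\begin{lem}\label{product}
Let $1\le s\le r$, $q\ge1$ and $\alpha=(8r)^{-q}$. Let $M\ge2$ and $\ve>0$ satisfy $\ve^\alpha\le1/M$. Let $I\subset[-1,1]$ be an open interval, and suppose that
$$
\|g_j\|_{C^{q-1}(I)}\le M\quad(1\le j\le s),\qquad\|p\|_{C^{q-1}(I)}\le\ve,
$$
and that $g_1\cdots g_s=p$ on a set $Y\subset I$ of $q$ points. Then $Y$ is a disjoint union of sets $Y_1,\dots,Y_s$, some possibly empty, such that each $g_j$ agrees on $Y_j$ with a polynomial $p_j$ of degree less than $q$ whose coefficients have modulus at most $\ve^\alpha$.
\end{lem}

\begin{proof}
We use induction on $q$. Pick $y\in Y$. At this point one of the factors has modulus at most $\ve^{1/r}$. Say that it is $g_1$, and put $a=g_1(y)$. If $q=1$, take $Y_1=Y$, $p_1=a$, and $p_j=0$ for $j>1$.

Let $q\ge2$. For $g\in C^{q-1}(I)$ put
$$
\wh g(x)=\frac{g(x)-g(y)}{x-y}=\int_0^1g'\big(y+t(x-y)\big)\,dt .
$$
Differentiation under the integral shows that $\|\wh g\|_{C^{q-2}(I)}\le\|g\|_{C^{q-1}(I)}$. The function $\psi=p-ag_2\cdots g_s$ equals $(g_1-a)g_2\cdots g_s$ on $Y$, and in particular vanishes at $y$. Therefore
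$$
\wh g_1\,g_2\cdots g_s=\wh\psi\quad\text{on }Y\setminus\{y\},\qquad\|\wh\psi\|_{C^{q-2}(I)}\le M^r\ve^{1/r}\le\ve^{1/(2r)} .
$$
Apply the inductive assumption with $\ve^{1/(2r)}$ in place of $\ve$. It gives a partition of $Y\setminus\{y\}$ and polynomials $p_1^*,p_2,\dots,p_s$ of degree less than $q-1$, with coefficients bounded by $\ve^{4\alpha}$. Add $y$ to the first set of the partition, and let $p_1(x)=a+(x-y)p_1^*(x)$. Then $g_1=p_1$ on this set, and the coefficients of $p_1$ are bounded by $3\ve^{4\alpha}\le\ve^\alpha$.
\end{proof}

\end{document}
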